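\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\hull}{\mathcal{C}}
\newcommand{\paren}[1]{\left( #1 \right)}
\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}

\title{Simultaneous reduction of a random lattice and its dual}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper determines how far a basis of a typical $n$-dimensional lattice and its dual basis can be reduced at the same time, a problem which goes back to H{\aa}stad and Lagarias \cite{HL} and Seysen \cite{Sey}.
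For all but an exponentially small proportion of lattices, we show that Seysen's condition number has the exact order $n^2$, and so does the distortion to $\Z^n$.
The published bounds were $\Omega(n)$ and $\exp(O(\log^2 n))$.
We also find the complete trade-off between the lengths of the two bases.
The proofs use Langlands' spectral expansion, together with a new density estimate for the non-tempered spectrum which is uniform in $n$.
\end{abstract}

\maketitle

\section{Introduction}
The reduction theories of Hermite, Korkine--Zolotarev and Minkowski produce short bases of a lattice $L\subset\R^n$, but they give poor control of the dual basis.
H{\aa}stad and Lagarias \cite{HL} took up the problem of reducing both at once.
Write a basis as the columns $b_1,\ldots,b_n$ of a matrix $B$, and let $b_1^*,\ldots,b_n^*$ be the dual basis, i.e. the rows of $B^{-1}$.
The quantity to be estimated is
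\[ S(L) = \min_{B\Z^n=L} \ \max_i \, \abs{b_i}\abs{b_i^*}, \]
now called Seysen's condition number.
They obtained $S(L)\le \exp(O(n^{1/3}))$.
Seysen \cite{Sey} improved this to $\exp(O(\log^2 n))$ by a recursive reduction of triangular matrices, and Maze \cite{Maze} made the constant explicit.
Bennett, Dadush and Stephens-Davidowitz \cite{BDS} applied Seysen's bases to the distortion between two lattices.
When one of the two is $\Z^n$, the distortion is
\[ \mathcal{D}(L) = \min_{B\Z^n=L} \norm{B}\norm{B^{-1}} \ge S(L), \]
where $\norm{\cdot}$ is the operator norm.

Seysen's estimate is still the best published one, even for a lattice drawn from the invariant probability measure on the space $X_n$ of lattices of covolume one; see \cite{DL} for a recent use of it in that setting.
In the other direction, Siegel's mean value formula \cite{Sie} shows that such a lattice and its dual rarely have a non-zero vector much shorter than $\sqrt n$, so typically $S(L)\gg n$.
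We will close this gap: the true order is $n^2$.

The question is a covering problem, since it asks how large a ball about $\Z^n$ must be in order to fill most of $X_n$.
In a fixed dimension, optimal covering theorems are deduced from density estimates in the sense of Sarnak and Xue \cite{SX}, which say that an automorphic form is rarer the further it is from being tempered.
See Golubev and Kamber \cite{GK} for this principle, and Blomer \cite{Blo}, Assing and Blomer \cite{AB} and Jana and Kamber \cite{JK} for $GL(n)$.
The constants in those papers depend on $n$, which for us is the only large parameter.

The closest earlier work with $n\to\infty$ is that of Kim and Venkatesh \cite{KV}.
Assuming the Riemann hypothesis, they use Eisenstein series to show that the number of Siegel-reduced bases of a random lattice is concentrated at its mean.
Their counting function is an incomplete Eisenstein series for the minimal parabolic.
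Ours has no such structure, and we must deal with the whole spectrum, cusp forms included.
No unproved hypothesis is needed, because in large dimension a possible failure of the Ramanujan conjecture is negligible beside the effect of the residual spectrum.

In section \ref{sect:Theta}, we bound the mean square of a theta series over the $n$-tuples of independent vectors of a lattice.
The main input is the reverse Minkowski theory of Regev and Stephens-Davidowitz \cite{RS}.

In section \ref{sect:Poincare}, we construct a Poincar\'e series supported near $\Z^n$.
Its Hecke translates are dominated by the theta series, and so they are small on average.

In section \ref{sect:Density}, we convert this into a density estimate, using the description of the residual spectrum by M{\oe}glin and Waldspurger \cite{MW}.

In section \ref{sect:Covering}, we spread the Poincar\'e series over a large ball and estimate the variance of the result.
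The consequences for the lengths of a basis and its dual are drawn in section \ref{sect:Lengths}.

We now state the results.
In each of them, $C$ is an absolute constant and $n$ is sufficiently large.

\begin{thm}
\label{thm:Seysen}
For all $L\in X_n$ outside a set of measure at most $e^{-n}$,
\[ C^{-1} n^2 \le S(L) \le \mathcal{D}(L) \le C n^2. \]
\end{thm}

One may shorten the basis at the expense of its dual, and the exact cost is the following.

\begin{thm}
\label{thm:Tradeoff}
Let $a,a^*>\frac12$, possibly depending on $n$, satisfy
\[ \frac1a+\frac1{a^*}=2. \]
Then every $L\in X_n$ outside a set of measure at most $e^{-n}$ has a basis with
\[ \norm{B}\le Cn^a, \qquad \norm{B^{-1}}\le Cn^{a^*}, \]
and has no basis with
\[ \max_i\abs{b_i}\le C^{-1}n^a, \qquad \max_i\abs{b_i^*}\le C^{-1}n^{a^*}. \]
\end{thm}

Both theorems come from a statement about all of the singular values of a basis.
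Let $\fa\subset\R^n$ be the space of vectors with coordinate sum zero, and let $\kappa(B)\in\fa$ list the logarithms of the singular values of $B$ in decreasing order.
For $H\in\fa$, let $\hull(H)$ be the convex hull of the permutations of $H$, and put
\[ \omega(H)=\sum_{i<j}\abs{H_i-H_j}, \qquad \square_c=\set{x\in\fa : \max_i\abs{x_i}\le c}. \]

\begin{thm}
\label{thm:Covering}
Let $\Delta\ge0$.
\begin{enumerate}
\item[(i)] Suppose $H\in\fa$ and $\omega(H)\ge\frac12n^2\log n+\Delta$.
The lattices in $X_n$ which have no basis with $\kappa(B)\in\hull(H)+\square_4$ form a set of measure at most $\exp(Cn-\Delta/n)$.
\item[(ii)] The lattices in $X_n$ which have a basis with $\omega(\kappa(B))\le\frac12n^2\log n-\Delta$ form a set of measure at most $\exp(Cn^2-\Delta)$.
\end{enumerate}
\end{thm}

On $\hull(H)+\square_4$ we have $\omega\le\omega(H)+4n^2$.
So whatever the direction of $H$, the passage from almost no lattices to almost all of them occurs at $\omega(H)=\frac12n^2\log n+O(n^2)$.
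Part (ii) is a volume computation, and part (i) says that volume is the only obstruction.

Seysen's order of magnitude reappears at one end of Theorem \ref{thm:Tradeoff}.
If $a=\frac12+\frac{c}{\log n}$, then $a^*=\frac12+\frac{\log n}{4c}$.
Hence, among the bases of a random lattice whose vectors have length at most a large fixed multiple of $\sqrt n$, the least value of $\max_i\abs{b_i^*}$ is $\exp(\Theta(\log^2n))$.

A note on scope:
Theorem \ref{thm:Seysen} shows that no bound for $S(L)$ smaller than $n^2$ can hold for all lattices, but it gives no upper bound on the exceptional set, and we do not determine the worst-case order.
The proof does not give an efficient algorithm for finding the basis.

\section{Background}
\subsection{Groups, lattices and measures}
Throughout, $n$ is sufficiently large and $C$ is an absolute constant which may change from line to line.
The absolute constants $C_0$, $C_1$ and $A$ are fixed once chosen.
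We write $\abs{X}$ for the Frobenius norm of a matrix.

Let $G=\set{g\in GL(n,\R):\abs{\det g}=1}$, $K=O(n)$ and $\Gamma=GL(n,\Z)$, so that $X_n=G/\Gamma$.
To a bounded, compactly supported function $F$ on $G$ we attach the Poincar\'e series
\[ P_F(L)=\sum_{B\Z^n=L}F(B), \]
which is a bounded function on $X_n$.
We normalize the Haar measure on $G$ by
\begin{align}
\label{eq:Unfold}
	\int_{X_n}P_F(L)\,dL=\int_GF(g)\,dg.
\end{align}
By Minkowski's volume formula (see \cite{Sie}), Lebesgue measure on the $n\times n$ matrices is then
\begin{align}
\label{eq:Lebesgue}
	dX=n\,c_n\,u^{n^2}\,\frac{du}{u}\,dg, \qquad X=ug,\ u>0,\ g\in G,
\end{align}
where $c_n=\zeta(2)\cdots\zeta(n)$ lies between $1$ and $3$.

The covolume of a lattice $M$ in its span is $\det M$, with $\det\set{0}=1$, and its dual is $M^*$.
A sublattice $M_1$ is primitive if $M/M_1$ is torsion-free.
In that case we identify $M/M_1$ with the projection of $M$ orthogonal to $M_1$.
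We call $M$ \emph{weakly stable} if all of its sublattices, of any rank, have covolume at least one, and \emph{stable} if in addition $\det M=1$.

For a real vector $x$, let $s_j(x)$ be the sum of its $j$ largest coordinates.
For $x,H\in\fa$, the classical majorization criterion says that $x\in\hull(H)$ if and only if $s_j(x)\le s_j(H)$ for all $j$.
The vector $\rho=(\frac{n-1}2,\frac{n-3}2,\ldots,\frac{1-n}2)$ has $s_j(\rho)=\frac12j(n-j)$, and
\begin{align}
\label{eq:Omega}
	\omega(x)=2\max_{w\in S_n}\langle\rho,wx\rangle=2\sum_{j=1}^{n-1}s_j(x), \qquad x\in\fa.
\end{align}

\subsection{Two integration formulae}
Let $\E_{m,v}$ denote the mean over lattices of rank $m$ and covolume $v$, with respect to the invariant probability measure.
Duality carries $\E_{m,v}$ to $\E_{m,1/v}$.
For $1\le j<m$ and $f\ge0$, the formula of Siegel \cite{Sie} and Rogers \cite{Rog} is
\begin{align}
\label{eq:Siegel}
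	\E_{m,v}\sum_{\substack{x_1,\ldots,x_j\in M\\ \text{independent}}}f(x_1,\ldots,x_j)=v^{-j}\int_{\R^{mj}}f.
\end{align}

Now let $f_1,f_2\ge0$ be isometry-invariant functions of lattices of ranks $j$ and $n-j$, where $1\le j<n$.
Then
\begin{align}
\label{eq:Parabolic}
	\E_{n,v}\sum_{\substack{N_1\subset N\text{ primitive}\\ \rank N_1=j}}f_1(N_1)f_2(N/N_1)
	=\frac{c_{n,j}}{v^j}\int_0^\infty(\E_{j,\delta}f_1)(\E_{n-j,v/\delta}f_2)\,\delta^n\frac{d\delta}{\delta}
\end{align}
for a constant $c_{n,j}$ whose value we will not need; compare \cite{Thu,SW}.
Indeed, the primitive sublattices of rank $j$ in $\Z^n$ form one $\Gamma$-orbit, so we may unfold and use the Iwasawa coordinates of the corresponding parabolic subgroup.
Its modular character contributes $(\det N_1)^{n-j}(\det N/N_1)^{-j}=\delta^nv^{-j}$.

\subsection{Gaussian sums}
Put
\[ \theta(M)=\sum_{x\in M}e^{-\pi\abs{x}^2}, \qquad
\Theta_j(M)=\sum_{\substack{x_1,\ldots,x_j\in M\\ \text{independent}}}e^{-\pi(\abs{x_1}^2+\cdots+\abs{x_j}^2)}, \]
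with $\Theta_0=1$.
We use three standard consequences of Poisson summation, as in Banaszczyk \cite{Ban}.
The first is $\theta(M)=\theta(M^*)/\det M$.
Applying this twice gives the second: for an invertible linear map $T$ of the span of $M$,
\begin{align}
\label{eq:Contract}
	\theta(TM)\le\abs{\det T}^{-1}\theta(M) \qquad\text{if }\norm{T}\le1.
\end{align}
The third is that the Gaussian sum over a translate of a lattice is at most the sum over the lattice.
So for primitive $M_1\subset M$ and $y\in M/M_1$,
\begin{align}
\label{eq:Fibre}
	\sum_{\substack{x\in M\\ x\mapsto y}}e^{-\pi\abs{x}^2}\le\theta(M_1)e^{-\pi\abs{y}^2}, \qquad \theta(M)\le\theta(M_1)\,\theta(M/M_1).
\end{align}

Regev and Stephens-Davidowitz \cite[Theorem 6.7]{RS} prove that the covering radius of a stable lattice of rank $j$ is $O(\sqrt j)$ times the largest isotropic constant of a symmetric convex body of dimension at most $j$.
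Klartag and Lehec \cite{KL} prove that these isotropic constants are bounded.
Thus the Voronoi cell $\mathcal V$ of a stable lattice $M$, which is symmetric and has volume one, lies in the ball of radius $C\sqrt j$.
It follows that
\[ 1=\sum_{x\in M}\int_{\mathcal V}e^{-\pi\abs{x+y}^2}dy
=\sum_{x\in M}e^{-\pi\abs{x}^2}\int_{\mathcal V}e^{-\pi\abs{y}^2}\cosh(2\pi\langle x,y\rangle)\,dy\ge e^{-Cj}\theta(M). \]
If $M$ is only weakly stable, choose a non-zero sublattice $M_1$ for which $c=(\det M_1)^{1/\rank M_1}$ is least.
Then $c\ge1$, $M_1$ is primitive, $c^{-1}M_1$ is stable and $M/M_1$ is weakly stable.
By \eqref{eq:Fibre} and induction on the rank, there is an absolute $C_0\ge2$ such that
\begin{align}
\label{eq:RevMink}
	\theta(M)\le C_0^{\rank M} \qquad\text{for every weakly stable }M.
\end{align}

\subsection{The spectral expansion}
\label{sect:Spectral}
Let $\mathcal H=L^2(K\backslash X_n)$.
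For a bi-$K$-invariant $F\in C_c^\infty(G)$ and an integer $D\ge1$, define operators on $\mathcal H$ by
\[ R_Ff(L)=\int_GF(g)f(g^{-1}L)\,dg, \qquad T_Df(L)=D^{1-n}\sum_{[L:L']=D}f(D^{-1/n}L'). \]
We write $\widehat F(\mu)$, $\mu\in\fa\otimes\C$, for the spherical transform, parameterized so that the tempered $\mu$ are purely imaginary and $\widehat F(\rho)=\int_GF$.

We use the theorems of Langlands \cite{Lan} and M{\oe}glin and Waldspurger \cite{MW} in the following form.
There is a measure space $\Omega$ and a unitary isomorphism $\mathcal H\cong L^2(\Omega)$ under which $R_F$ and $T_D$ become multiplication by
\[ \widehat F(\mu_\infty) \qquad\text{and}\qquad \widetilde\lambda(D):=D^{\frac{1-n}2}\lambda(D). \]
Here each point of $\Omega$ has parameters $\mu_\infty\in\fa\otimes\C$ and $\mu_p\in\C^n$ for each prime $p$, and
\begin{align}
\label{eq:Euler}
	\sum_{m\ge0}\lambda(p^m)x^m=\prod_{i=1}^n\paren{1-p^{\mu_{p,i}}x}^{-1}.
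\end{align}
The parameters arise from a decomposition $n=n_1l_1+\cdots+n_sl_s$ and unitary cuspidal automorphic representations $\sigma_j$ of $GL(n_j)$ over $\Q$, spherical at every place.
For each $p\le\infty$, the coordinates of $\mu_p$ are
\begin{align}
\label{eq:Strings}
	\mu_{p,i}(\sigma_j)+\tfrac{l_j+1}2-m, \qquad 1\le j\le s,\quad 1\le i\le n_j,\quad 1\le m\le l_j.
\end{align}
Unitarity of the central character and the bound of Jacquet and Shalika \cite{JS} (see also \cite[Appendix]{RuSa}) give
\begin{align}
\label{eq:JS}
	\sum_{i=1}^{n_j}\operatorname{Re}\mu_{p,i}(\sigma_j)=0, \qquad \abs{\operatorname{Re}\mu_{p,i}(\sigma_j)}\le\tfrac12.
\end{align}
Other conventions replace some $\mu_p$ by $-\mu_p$, which affects nothing below.

Put $l=\max_jl_j$ and $k=n-l$, and let $\Omega_k$ be the part of $\Omega$ with a given value of $k$, $0\le k\le n-1$.
Then $\Omega_0$ corresponds to the constant functions.
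If $k<n/2$, exactly one index $j$ has $l_j=l$.
For this index $n_j=1$, so $\sigma_j=\abs{\cdot}^{it}$ for a real number $t$, and $\mu_{p,1}(\sigma_j)=it$ at every place.
We regard $t$ as a function on $\Omega_k$.

Finally, we need the Paley--Wiener theorem for the spherical transform with convex supports; see Anker \cite{Ank} or Opdam \cite[Section 8]{Opd}.
Let $\psi$ be a smooth, permutation-invariant function on $\fa$, supported in a set $\hull(H')$.
Then there is a bi-$K$-invariant $F\in C_c^\infty(G)$ with
\begin{align}
\label{eq:PW}
	\widehat F(\mu)=\int_\fa\psi(x)e^{\langle\mu,x\rangle}dx, \qquad F(g)=0\ \text{ unless }\ \kappa(g)\in\hull(H').
\end{align}
The set $\hull(H)+\square_1$ has this form, with $s_j(H')=s_j(H)+\min(j,n-j)$.

\section{The theta series}
\label{sect:Theta}
For a lattice $M$ of rank $n$, we regard the elements of $M^n$ as square matrices and define
\[ \Psi(M)=\frac{(\det M)^n}{J}\sum_{X\in M^n}\abs{\det X}^ne^{-\pi\abs{X}^2}, \qquad J=\int\abs{\det X}^ne^{-\pi\abs{X}^2}dX. \]
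This is a kernel of the type used by Godement and Jacquet \cite{GJ}.
It is a normalized Riemann sum in $n^2$ variables, and our aim is to bound its mean square by $C^n$.
A loss of $C^{n^2}$ would be too large.
The weight $\abs{\det X}^n$ is included to concentrate the sum on well-conditioned matrices.

\subsection{Moments of a projection}
If $X$ is non-singular with columns $x_1,\ldots,x_n$, then
\begin{align}
\label{eq:GS}
	\abs{\det X}=\prod_{i=1}^n\abs{P_ix_i},
\end{align}
where $P_i$ is the projection orthogonal to $x_1,\ldots,x_{i-1}$, of rank $d=n+1-i$.
Hence $J=\prod_{d=1}^nJ_d$, where by Stirling's formula
\begin{align}
\label{eq:Stirling}
	J_d=\pi^{-n/2}\frac{\Gamma\paren{\frac{n+d}2}}{\Gamma\paren{\frac d2}}\ge e^{-1/6}\paren{\frac{n+d}{2\pi e}}^{n/2}\paren{\frac{n+d}{d}}^{(d-1)/2}.
\end{align}

The corresponding sums over $M$ are not much larger.
For $y\ge0$ and $\tau>0$, we have
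\begin{align}
\label{eq:Tilt}
	y^n\le\paren{\frac{n}{2\pi e\tau}}^{n/2}e^{\pi\tau y^2}.
\end{align}
If $P$ is an orthogonal projection of rank $d$ and $\tau<1$, then \eqref{eq:Contract} gives
\[ \sum_{x\in M}e^{\pi\tau\abs{Px}^2-\pi\abs{x}^2}\le(1-\tau)^{-d/2}\theta(M). \]
Taking $\tau=n/(n+d)$ and comparing with \eqref{eq:Stirling}, we obtain
\begin{align}
\label{eq:Moment}
	\sum_{x\in M}\abs{Px}^ne^{-\pi\abs{x}^2}\le e^{1/6}\sqrt{\frac{n+d}{d}}\,J_d\,\theta(M).
\end{align}
Taking instead $\tau=\frac12$ in \eqref{eq:Tilt} gives the cruder, termwise bound
\begin{align}
\label{eq:Termwise}
	\abs{Px}^ne^{-\pi\abs{x}^2}\le e^{1/6}\,2^{n/2}J_d\,e^{-\pi\abs{x}^2/2}.
\end{align}

\subsection{A pointwise bound}
Suppose $\det M<1$, and let $M_1$ have the least covolume among the sublattices of $M$ of all ranks.
(This is the choice underlying the canonical filtration; see Grayson \cite{Gra}.)
Then $M_1$ is primitive and non-zero, and the quotient $Q=M/M_1$ is weakly stable, of some rank $r$ with $0\le r\le n-1$.
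The lattice $M_1^*$ is also weakly stable.
Indeed, its primitive sublattices are the $(M_1/M_2)^*$ with $M_2\subset M_1$ primitive, and these have covolume $\det M_2/\det M_1\ge1$.

Every non-singular $X\in M^n$ has $r$ columns whose images in $Q$ are independent.
At the cost of a factor $\binom nr\le2^n$, we may assume they are the first $r$.
Insert \eqref{eq:GS}, and sum over $x_n,x_{n-1},\ldots,x_{r+1}$ in that order by \eqref{eq:Moment}.
To the remaining columns apply \eqref{eq:Termwise}.
By \eqref{eq:Fibre} and \eqref{eq:Contract}, the sum of $\prod_{i\le r}e^{-\pi\abs{x_i}^2/2}$ over these columns is at most
\[ \theta\big(M_1/\sqrt2\big)^r\,\Theta_r\big(Q/\sqrt2\big)\le2^{nr/2}\,\theta(M_1)^r\,\Theta_r\big(Q/\sqrt2\big). \]
The constants from \eqref{eq:Moment} and \eqref{eq:Termwise} multiply to at most
\[ e^{n/6}\binom{2n}{n}^{1/2}2^{nr/2}J\le3^n\,2^{nr/2}J. \]
Since $\theta(M)\le\theta(M_1)\theta(Q)$ and $(\det M)\,\theta(M_1)=(\det Q)\,\theta(M_1^*)$, we find
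\[ \Psi(M)\le6^n\,2^{nr}\,(\det Q)^n\,\theta(M_1^*)^n\,\theta(Q)^{n-r}\,\Theta_r\big(Q/\sqrt2\big). \]

By \eqref{eq:RevMink} and \eqref{eq:Contract}, we have $\theta(Q)\le C_0^r$ and $\Theta_r(Q/\sqrt2)\le(\sqrt2C_0)^{r^2}$.
We square the last display and keep one of the two factors $\Theta_r$.
With $C_1=6C_0^3$, the result is
\begin{align}
\label{eq:Pointwise}
	\Psi(M)^2\le36^n\,C_1^{nr}\,(\det Q)^{2n}\,\Theta_r\big(Q/\sqrt2\big)\,\theta(M_1^*)^{2n}.
\end{align}

\subsection{A high moment of the Gaussian sum}
Let $W(N)=\theta(N)^{2n}$ if $N$ is weakly stable, and $W(N)=0$ otherwise.

\begin{prop}
\label{prop:HighMoment}
If $1\le m\le n$ and $V\ge C_0^{6n}$, then $\E_{m,V}W\le4^n$.
\end{prop}
\begin{proof}
Let $N$ be weakly stable, and expand $\theta(N)^{2n}$ as a sum over $2n$-tuples of vectors.
A tuple spanning a space of dimension $j$ has $j$ independent members.
The others lie in the intersection of $N$ with the span of these, which is weakly stable of rank $j$.
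So by \eqref{eq:RevMink},
\[ \theta(N)^{2n}\le\sum_{j=0}^m\binom{2n}{j}C_0^{2nj}\,\Theta_j(N). \]
For $j<m$, the mean of $\Theta_j$ is $V^{-j}$ by \eqref{eq:Siegel}.
For $j=m\ge2$, we use $\Theta_m(N)\le C_0^m\Theta_{m-1}(N)$, and the right side has mean $C_0^mV^{1-m}$.
For $j=m=1$, we have $\Theta_1(N)=\sum_{a\ne0}e^{-\pi a^2V^2}\le V^{-1}$.
In every case, the integral of $\Theta_j$ over the weakly stable lattices is at most $C_0^jV^{-j/2}$.
Therefore
\[ \E_{m,V}W\le\paren{1+C_0^{2n+1}V^{-1/2}}^{2n}\le4^n. \qedhere \]
\end{proof}

\subsection{The mean square}
Put $A=\max(C_0^6,2C_1)$, and suppose $\det M=v\le A^{-n}$.
We pass to the dual lattice $N=M^*$ and its primitive sublattice $N_1=Q^*$.
Then $N/N_1=M_1^*$ and $\det N_1\le1$.
Summing \eqref{eq:Pointwise} over all possible $N_1$ gives
\[ \Psi(M)^2\le36^n\sum_{r=0}^{n-1}C_1^{nr}\sum_{\substack{N_1\subset N\text{ primitive}\\ \rank N_1=r,\ \det N_1\le1}}\frac{\Theta_r\big(N_1^*/\sqrt2\big)}{(\det N_1)^{2n}}\,W(N/N_1). \]

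Each quotient $N/N_1$ here has covolume at least $1/v$, so Proposition \ref{prop:HighMoment} applies to it.
For $r=0$, the mean of the inner sum is thus at most $4^n$.
For $r\ge1$, we use \eqref{eq:Parabolic} with covolume $1/v$, drop the restriction $\delta\le1$ after applying the proposition, and substitute $\delta\mapsto1/\delta$.
The mean of the inner sum is at most
\[ 4^nv^r\,c_{n,r}\int_0^\infty\E_{r,\delta}\big[\Theta_r(\,\cdot\,/\sqrt2)\big]\,\delta^n\frac{d\delta}{\delta}
=4^nv^r\,\E_{n,1}\big[\Theta_r(\,\cdot\,/\sqrt2)\big]=4^nv^r\,2^{nr/2}. \]
The first equality is \eqref{eq:Parabolic} again, since $r$ independent vectors lie in exactly one primitive sublattice of rank $r$.
The second is \eqref{eq:Siegel}.
As $C_1^n2^{n/2}v\le1$, we have shown

\begin{prop}
\label{prop:MeanSquare}
If $v\le A^{-n}$, then $\E_{n,v}\Psi^2\le n\,144^n$.
\end{prop}

\section{The Poincar\'e series}
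\label{sect:Poincare}
\subsection{Construction}
Give the $n\times n$ matrices the probability density $J^{-1}\abs{\det X}^ne^{-\pi\abs{X}^2}$.
Then $\Sigma=X^TX$ has density proportional to $(\det\Sigma)^{(n-1)/2}e^{-\pi\operatorname{tr}\Sigma}$, which is the Wishart law with $2n$ degrees of freedom.
So the singular values of $\sqrt{2\pi}X$ are distributed as those of a $2n\times n$ matrix of independent standard Gaussians.
By \cite[Theorem II.13]{DS}, with probability at least $1-2e^{-y^2/2}$ these all lie in
\[ \big[\sqrt{2n}-\sqrt n-y,\ \sqrt{2n}+\sqrt n+y\big]. \]
Take $y=\sqrt n/5$, and write $X=ug$ as in \eqref{eq:Lebesgue}.
Then with probability at least $\frac12$,
\[ \kappa(g)\in\square_3 \qquad\text{and}\qquad \tfrac1{12}\sqrt n\le u\le\tfrac{11}{10}\sqrt n. \]

In terms of
\[ Z(u)=\int_{\kappa(g)\in\square_3}e^{-\pi u^2\abs{g}^2}dg, \]
this says that
\[ \frac J2\le n\,c_n\int_{\sqrt n/12}^{11\sqrt n/10}u^{2n^2}Z(u)\,\frac{du}{u}. \]
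The interval has logarithmic length less than $3$.
We may therefore fix $u\le2\sqrt n$ with
\begin{align}
\label{eq:Zlower}
	u^{2n^2}Z(u)\ge\frac{J}{18n}.
\end{align}
Define
\[ F_0(g)=\begin{cases}Z(u)^{-1}e^{-\pi u^2\abs{g}^2}&\text{if }\kappa(g)\in\square_3,\\ 0&\text{otherwise,}\end{cases}
\qquad f_0=P_{F_0}. \]
Then $f_0\in\mathcal H$ is non-negative and has mean one.

\subsection{Hecke translates}
Put
\[ Y_0=(2A)^n\,n^{n/2}, \]
and let $Y\ge Y_0$.
For $L\in X_n$, the definitions give
\[ T_Df_0(L)=D^{1-n}\sum_{\substack{X\in L^n\\ \abs{\det X}=D}}F_0(D^{-1/n}X). \]
We rescale by setting $M=u(2Y)^{-1/n}L$ and $X'=u(2Y)^{-1/n}X$.
The covolume of $M$ is $v=u^n/(2Y)\le A^{-n}$.
If $Y\le D\le2Y$, then $\abs{\det X'}=Dv\ge u^n/2$, and so
\[ F_0(D^{-1/n}X)\le\frac{e^{-\pi\abs{X'}^2}}{Z(u)}\le\paren{\frac{2\abs{\det X'}}{u^n}}^n\frac{e^{-\pi\abs{X'}^2}}{Z(u)}. \]
Also $D^{1-n}\le Y\cdot Y^{-n}=Y(2v/u^n)^n$.
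Summing over $D$ and using \eqref{eq:Zlower},
\[ \sum_{Y\le D\le2Y}T_Df_0(L)\le Y\frac{4^nJ}{u^{2n^2}Z(u)}\Psi(M)\le18n\,4^n\,Y\,\Psi(M). \]
Every term on the left is non-negative, so Proposition \ref{prop:MeanSquare} yields

\begin{prop}
\label{prop:Hecke}
If $Y\ge Y_0$ and $\mathcal P$ is any set of integers in $[Y,2Y]$, then
\[ \Big\|\sum_{D\in\mathcal P}T_Df_0\Big\|_2\le C^n\,Y. \]
\end{prop}

\section{The non-tempered spectrum}
\label{sect:Density}
\subsection{A density estimate}
Let $\nu$ be the spectral measure of $f_0$.
That is, $\nu$ is the measure on $\Omega$ whose density is the squared modulus of the image of $f_0$ in $L^2(\Omega)$.
The next result is our analogue of the Sarnak--Xue estimate, with $n^{n^2/2}$ in the role of the covolume.

\begin{prop}
\label{prop:Density}
For $1\le k\le n-1$,
\begin{align}
\label{eq:DensityAll}
	\nu(\Omega_k)\le C^{kn}\,n^{(k+2)n/2}.
\end{align}
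For $1\le k\le n/3$, we also have
\begin{align}
\label{eq:DensityLow}
	\nu\paren{\Omega_k\cap\set{\abs{t}\le n^2}}\le C^{kn}\,n^{kn/2}.
\end{align}
\end{prop}
\begin{proof}
For the first bound, we detect a large Satake parameter by $n$ consecutive Hecke eigenvalues, as Blomer does in \cite{Blo}.
Fix a point of $\Omega_k$, and order the numbers $\alpha_i=2^{\mu_{2,i}}$ so that $\alpha_1$ has the largest modulus.
By \eqref{eq:Strings} and the first part of \eqref{eq:JS}, $\abs{\alpha_1}\ge2^{(l-1)/2}$.
Multiplying \eqref{eq:Euler} by $\prod_{i\ge2}(1-\alpha_ix)$ gives
\[ \alpha_1^m=\sum_{j=0}^{n-1}(-1)^je_j(\alpha_2,\ldots,\alpha_n)\,\lambda(2^{m-j}), \qquad m\ge n-1, \]
where the elementary symmetric polynomials satisfy $\abs{e_j}\le\binom{n-1}{j}\abs{\alpha_1}^j$.
So some $j$ has $\abs{\lambda(2^{m-j})}\ge2^{1-n}\abs{\alpha_1}^{m-j}$.

Let $\mathcal T$ be the set of the $n$ powers of two in $[Y_0,2^nY_0)$.
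We have shown that at each point of $\Omega_k$, some $D\in\mathcal T$ has $|\widetilde\lambda(D)|\ge2^{-n}D^{-k/2}$.
By Proposition \ref{prop:Hecke} with $Y=D$ and $\mathcal P=\set{D}$,
\[ \nu(\Omega_k)\le4^n\sum_{D\in\mathcal T}D^k\norm{T_Df_0}_2^2\le C^n\,(2^nY_0)^{k+2}. \]
This proves \eqref{eq:DensityAll}.

For the second bound, we recover the factor $Y_0^2$ by using many primes at once.
Divide $[Y_0,2Y_0]$ into $n^3$ equal intervals.
Since $\log Y_0\ll n\log n$, Chebyshev's estimate shows that one of them contains a set $\mathcal P$ of at least $Y_0/n^5$ primes.
On $\Omega_k$ with $k\le n/3$, one coordinate of $\mu_p$ is $\frac{l-1}2+it$.
By \eqref{eq:Strings} and \eqref{eq:JS}, the others have real part at most $\max(\frac{l-3}2,\frac k2)=\frac{l-3}2$.
Hence
\[ \widetilde\lambda(p)=p^{-k/2+it}\paren{1+O(n/p)}. \]
If $\abs{t}\le n^2$, then $t\log p$ varies by at most $1/n$ over $\mathcal P$, so
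\[ \Big|\sum_{p\in\mathcal P}\widetilde\lambda(p)\Big|\ge\frac{Y_0}{2n^5}\,(2Y_0)^{-k/2}. \]
By Proposition \ref{prop:Hecke}, the set on which this holds has $\nu$-measure at most $C^n(2Y_0)^k$.
This proves \eqref{eq:DensityLow}.
\end{proof}

\subsection{The real parts of the spectral parameters}
\label{sect:Width}
We next show that $k$ also controls the archimedean parameter.
Say that a vector $x\in\R^m$ with coordinate sum zero has \emph{width at most $\beta$} if
\[ s_j(x)\le\frac\beta2\cdot\frac{j(m-j)}{m}, \qquad 0\le j\le m. \]
For $m=n$, this means that $x\in\hull(\frac\beta n\rho)$.
We need four properties.
\begin{enumerate}
\item The string $(\frac{m-1}2,\frac{m-3}2,\ldots,\frac{1-m}2)$ has width at most $m$.
\item If all $\abs{x_i}\le c$, then $s_j(x)\le c\min(j,m-j)$, so $x$ has width at most $4c$.
\item Width is subadditive, since each $s_j$ is.
\item A concatenation of vectors of width at most $\beta$ has width at most $\beta$.
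\end{enumerate}
For the last, suppose the pieces have lengths $m_i$ and contain $j_i$ of the $j$ largest coordinates.
The concavity of $y(1-y)$ gives $\sum_ij_i(m_i-j_i)/m_i\le j(m-j)/m$, as required.

By \eqref{eq:Strings} and \eqref{eq:JS}, $\operatorname{Re}\mu_\infty$ is a concatenation of strings of length at most $l$, plus an element of $\square_{1/2}$.
So its width is at most $l+2$.
When $k\le n/3$ we can do slightly better.
The $k$ coordinates outside the longest string have sum zero and modulus at most $k/2$.
They form a vector of width at most $2k\le l$, and so $\operatorname{Re}\mu_\infty$ has width at most $l$.
Writing
\[ k'=\begin{cases}k&\text{if }1\le k\le n/3,\\ k-2&\text{if }n/3<k\le n-1,\end{cases} \]
we have obtained

\begin{prop}
\label{prop:Width}
On $\Omega_k$, $\operatorname{Re}\mu_\infty\in\hull\big((1-\tfrac{k'}n)\rho\big)$.
\end{prop}

\section{The covering theorem}
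\label{sect:Covering}
\subsection{The test function}
Let $H$ and $\Delta$ be as in Theorem \ref{thm:Covering}(i).
Only the support of the test function matters to us, so it need not be positive, and we are free to prescribe its spherical transform.
The choice below is a higher-rank version of the Chebyshev polynomials used by Lubotzky, Phillips and Sarnak \cite{LPS} and Nestoridi and Sarnak \cite{NS} to bound distances in Ramanujan graphs.

Fix a smooth, even $\chi\ge0$ on $\R$, supported in $[-1,1]$ and with integral one.
Set
\[ \phi(\mu)=\prod_{i=1}^n\int_\R\chi(x)e^{x\mu_i/n}dx, \qquad \Phi(\mu)=\frac1{n!}\sum_{w\in S_n}e^{\langle\mu,wH\rangle}. \]
On $\fa\otimes\C$, $\phi$ is the Laplace transform of the orthogonal projection to $\fa$ of the density $\prod_in\chi(nx_i)$.
This projection is smooth, symmetric and supported in $\square_{2/n}$.
Likewise $\Phi$ is the Laplace transform of a symmetric measure on $\hull(H)$.
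So \eqref{eq:PW} provides a function $F$, supported where $\kappa(g)\in\hull(H)+\square_1$, with
\[ \widehat F(\mu)=\frac{\phi(\mu)\Phi(\mu)}{\phi(\rho)\Phi(\rho)}. \]
Note that $\int_GF=1$, and that $\phi(\rho)\ge1$ because $\chi$ is even.

We estimate the two factors on $\Omega_k$, $k\ge1$.
The function $\Phi$ is convex and symmetric on $\fa$.
With $\eta=1-k'/n$, Proposition \ref{prop:Width} and Jensen's inequality give
\[ \abs{\Phi(\mu_\infty)}\le\Phi(\operatorname{Re}\mu_\infty)\le\Phi(\eta\rho)\le\Phi(\rho)^\eta. \]
By \eqref{eq:Omega}, $\Phi(\rho)\ge n^{-n}e^{\omega(H)/2}$, and therefore
\begin{align}
\label{eq:PhiBound}
	\abs{\frac{\Phi(\mu_\infty)}{\Phi(\rho)}}^2\le\Phi(\rho)^{-2k'/n}\le\paren{n^2\,n^{-n/2}\,e^{-\Delta/n}}^{k'}.
\end{align}

For the other factor, we claim that
\begin{align}
\label{eq:phiBound}
	\int_{\Omega_k}\abs{\phi(\mu_\infty)}^2d\nu\le\paren{C^n\,n^{n/2}}^{k'}.
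\end{align}
Since $\abs{\operatorname{Re}\mu_{\infty,i}}\le n/2$, each of the $n$ integrals defining $\phi(\mu_\infty)$ is at most $e^{1/2}$ in modulus.
After an integration by parts, it is also $O(n/\abs{\mu_{\infty,i}})$.
If $k>n/3$, the claim follows from \eqref{eq:DensityAll}, because $k\le2k'$ and the surplus factor $n^{2n}$ is at most $e^{6kn}$.
If $k\le n/3$, the part with $\abs{t}\le n^2$ is covered by \eqref{eq:DensityLow}.
On the part with $\abs{t}>n^2$, at least $2n/3$ coordinates of $\mu_\infty$ have modulus greater than $n^2$.
There $\abs{\phi(\mu_\infty)}^2\le C^nn^{-4n/3}$, which outweighs the surplus factor $n^n$ in \eqref{eq:DensityAll}.

\subsection{The variance}
Consider
\[ f=R_Ff_0=P_{F*F_0}. \]
Its mean is one, by \eqref{eq:Unfold}.
The spectral expansion, with \eqref{eq:PhiBound} and \eqref{eq:phiBound}, gives
\begin{align}
\label{eq:Variance}
	\norm{f-1}_2^2=\sum_{k=1}^{n-1}\int_{\Omega_k}\big|\widehat F(\mu_\infty)\big|^2d\nu\le\sum_{k=1}^{n-1}\paren{C^ne^{-\Delta/n}}^{k'}.
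\end{align}

Multiplying a matrix by an element of the support of $F_0$ changes each of its singular values by a factor of at most $e^3$.
So $F*F_0$ is supported where $\kappa(g)\in\hull(H)+\square_4$.
If $L$ has no basis in this set, then $f(L)=0$.
The measure of such $L$ is therefore at most $\norm{f-1}_2^2$.
Every $k'$ is at least one, so if $C^ne^{-\Delta/n}\le1$, then \eqref{eq:Variance} bounds this measure by $nC^ne^{-\Delta/n}$.
Otherwise the same bound is trivial.
This proves Theorem \ref{thm:Covering}(i).

\subsection{The volume obstruction}
For a decreasing $x\in\fa$, put $y_i=x_i-x_{i+1}$.
By the Cartan integration formula, the image of $dg$ under $\kappa$ is
\[ \gamma_n\prod_{i<j}2\sinh(x_i-x_j)\,dy_1\cdots dy_{n-1} \]
for some constant $\gamma_n$.
To bound it, let $E\subset G$ be the set on which $\frac1n\le y_i\le\frac2n$ for all $i$.
Since
\[ \prod_{i<j}\frac{j-i}{n}\ge\paren{\frac{n!}{n^n}}^n\ge e^{-n^2}, \]
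the Haar measure of $E$ is at least $\gamma_ne^{-n^2}n^{-n}$.
On the other hand, the matrices $ug$ with $0<u\le1$ and $g\in E$ lie in the ball of radius $e^2\sqrt n$ in $\R^{n^2}$.
This ball has volume at most $(2\pi e^5/n)^{n^2/2}$.
Comparing the two by \eqref{eq:Lebesgue} gives $\gamma_n\le e^{Cn^2}n^{-n^2/2}$.

Now $\prod_{i<j}2\sinh(x_i-x_j)\le e^{\omega(x)}$, and $\omega(x)\le\frac12n^2\log n$ forces $0\le y_i\le n^3$.
Integrating over $y$, we conclude

\begin{prop}
\label{prop:Volume}
For $\Delta\ge0$, the set of $g\in G$ with $\omega(\kappa(g))\le\frac12n^2\log n-\Delta$ has Haar measure at most $\exp(Cn^2-\Delta)$.
\end{prop}

By \eqref{eq:Unfold}, the measure of the lattices having a basis in a given subset of $G$ is at most the Haar measure of that subset.
This proves Theorem \ref{thm:Covering}(ii).

\section{The lengths of a basis and its dual}
\label{sect:Lengths}
\subsection{The trade-off}
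For $\alpha,\beta\ge0$, put
\[ \xi(\alpha,\beta)=\frac{\alpha\beta}{\alpha+\beta}, \qquad \xi(0,0)=0. \]
This function is concave and homogeneous of degree one, so for $c\ge0$,
\begin{align}
\label{eq:Super}
	\xi(\alpha+c,\beta+c)\ge\xi(\alpha,\beta)+\tfrac c2.
\end{align}
Let $H(\alpha,\beta)\in\fa$ be the decreasing vector with $s_j=\min(j\alpha,(n-j)\beta)$.
Its coordinates lie in $[-\beta,\alpha]$.
The region under the graph of $\min(y\alpha,(n-y)\beta)$ on $[0,n]$ is a triangle of height $n\,\xi(\alpha,\beta)$.
Comparing the sum in \eqref{eq:Omega} with its area gives
\begin{align}
\label{eq:Tent}
	(n^2-2n)\,\xi(\alpha,\beta)\le\omega(H(\alpha,\beta))\le n^2\,\xi(\alpha,\beta).
\end{align}

Suppose $B\in G$ satisfies $\abs{b_i}\le e^\alpha$ and $\abs{b_i^*}\le e^\beta$ for all $i$.
By Hadamard's inequality, this is only possible if $\alpha,\beta\ge0$.
Since $\abs{B}^2\le ne^{2\alpha}$, the $i$-th singular value of $B$ is at most $e^\alpha\sqrt{n/i}$.
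Hence
\[ s_j(\kappa(B))\le j\alpha+\tfrac12\log\frac{n^j}{j!}\le j\alpha+\frac n2. \]
In the same way, $s_j(\kappa(B))=s_{n-j}(\kappa(B^{-1}))\le(n-j)\beta+\frac n2$.
So by \eqref{eq:Omega} and \eqref{eq:Tent},
\begin{align}
\label{eq:LengthsToOmega}
	\omega(\kappa(B))\le n^2\,\xi(\alpha,\beta)+n^2.
\end{align}

To prove Theorem \ref{thm:Tradeoff}, take $\alpha=a\log n$ and $\beta=a^*\log n$, so that $\xi(\alpha,\beta)=\frac12\log n$.
Let $c$ be a sufficiently large absolute constant.
By \eqref{eq:Super} and \eqref{eq:Tent}, Theorem \ref{thm:Covering}(i) applies to $H(\alpha+c,\beta+c)$ with $\Delta=cn^2/4$.
Outside a set of measure $e^{-2n}$, it gives a basis with
\begin{align}
\label{eq:Upper}
	\norm{B}\le e^{c+4}n^a, \qquad \norm{B^{-1}}\le e^{c+4}n^{a^*}.
\end{align}
Conversely, suppose a basis has $\abs{b_i}\le e^{\alpha-c}$ and $\abs{b_i^*}\le e^{\beta-c}$ for all $i$.
Then \eqref{eq:LengthsToOmega} and \eqref{eq:Super} give
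\[ \omega(\kappa(B))\le\tfrac12n^2\log n-\paren{\tfrac c2-1}n^2. \]
By Theorem \ref{thm:Covering}(ii), the lattices with such a basis have measure at most $e^{-2n}$.
This proves Theorem \ref{thm:Tradeoff}.

\subsection{Seysen's condition number}
The upper bound in Theorem \ref{thm:Seysen} is \eqref{eq:Upper} with $a=a^*=1$, and it fails on a set of measure at most $e^{-2n}$.
The lower bound needs one more step, because $S(L)$ allows the $b_i$ to have different lengths.

By \eqref{eq:Siegel}, the set of $L$ for which $L$ or $L^*$ has a non-zero vector of length less than one has measure at most $e^{-2n}$.
We discard it.
Let $s=\frac12e^{-4c}n^2$ with $c$ a sufficiently large absolute constant, and suppose $B$ is a basis of $L$ with $\abs{b_i}\abs{b_i^*}\le s$ for all $i$.
Then $1\le\abs{b_i}\le s$.
Choose integers $m_i$ with $2^{m_i}\le\abs{b_i}<2^{m_i+1}$, let $\bar m$ be their mean, and put
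\[ d=2^{\bar m}\diag(2^{-m_1},\ldots,2^{-m_n})\in G. \]
As $0\le m_i\le2\log_2n$, there are at most $n^n$ possibilities for $d$.

The columns of $Bd$ have length at most $2^{1+\bar m}$, and the rows of its inverse have length at most $2^{-\bar m}s$.
Since $\xi(\alpha,\beta)\le\frac14(\alpha+\beta)$, \eqref{eq:LengthsToOmega} gives
\[ \omega(\kappa(Bd))\le\tfrac14n^2\log(2s)+n^2=\tfrac12n^2\log n-(c-1)n^2. \]
Thus $B$ lies in one of at most $n^n$ right translates of the set in Proposition \ref{prop:Volume}, with $\Delta=(c-1)n^2$.
Haar measure on $G$ is right-invariant, so the lattices having such a basis form a set of measure at most
\[ n^n\exp\paren{(C+1-c)n^2}\le e^{-2n}. \]
The three exceptional sets have total measure less than $e^{-n}$, and Theorem \ref{thm:Seysen} follows.

\end{document}
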